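\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand{\R}{\mathbb R}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Unique continuation below the scaling exponent]{Unique continuation for magnetic Schr\"odinger operators with supercritical magnetic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove weak unique continuation for $-(\nabla+iA)^2+V$ in every dimension $n\ge3$ when $A$ is real and locally in $L^p$ for some $p>n-1$. The electric potential is locally in $L^{p/2}$, with a subcritical negative part. The same holds for the conductivity equation with a uniformly elliptic scalar conductivity in $W^{1,p}$, $p>n-1$. The scale-invariant exponent is $p=n$, and it is known to be optimal for general first-order terms. To go below it, we combine the maximum principle with an average over exponential weights, taken with respect to the Hessian measure of an $(n-1)$-convex envelope.
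\end{abstract}
\maketitle

\section{Unique continuation for Schr\"odinger operators}

Let $\Omega\subset\R^n$ be a connected open set, where $n\ge3$. Given a real vector field $A$ and a real function $V$, write $\nabla_A=\nabla+iA$ and consider the equation
\begin{equation}\label{mag}
-\nabla_A^2u+Vu=0\quad\text{in }\Omega .
\end{equation}
A solution is a function $u\in L^2_\loc$ with $\nabla_Au\in L^2_\loc$ and $Vu\in L^1_\loc$ that satisfies \eqref{mag} in distributions. The equation has the weak unique continuation property if the only solution vanishing on a nonempty open set is zero. The problem is to determine how singular the coefficients can be.

\begin{theorem}\label{main}
Let $p>n-1$. Suppose that $A\in L^p_\loc(\Omega;\R^n)$, that $V\in L^{p/2}_\loc(\Omega;\R)$, and that the negative part $V_-$ is in $L^{p_0}_\loc$ for some $p_0>n/2$. Then \eqref{mag} has the weak unique continuation property.
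\end{theorem}

\begin{theorem}\label{cond}
Let $p>n-1$, and let $\gamma\in W^{1,p}_\loc(\Omega)$ be bounded above and below by positive constants. If $u\in H^1_\loc(\Omega)$ solves $\dv(\gamma\nabla u)=0$ and vanishes on a nonempty open set, then $u=0$.
\end{theorem}

The magnetic Hamiltonian is defined as a quadratic form whenever $A\in L^2_\loc$ and $0\le V\in L^1_\loc$. It is an old question how much of the class of well-defined Hamiltonians has unique continuation (see \cite{Si,KS}). In three dimensions, Theorem \ref{main} reaches every exponent above these endpoints.

Unique continuation for $V\in L^{n/2}_\loc$ was proved by Jerison and Kenig \cite{JK}. Wolff \cite{Wo} treated gradient terms with coefficients in $L^n_\loc$, which covers conductivities in $W^{1,n}$. Koch and Tataru \cite{KT1} extended the theory to variable coefficients and to terms in divergence form. There are refinements to small potentials in Morrey and weak Lebesgue spaces \cite{CS,LW}, and results under conditions on the magnetic field \cite{Ku,AZ}. These hypotheses are critical or subcritical with respect to scaling. So is the recent theorem of Liu \cite{Li} for scalar conductivities in $C^{1/2}$.

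For general lower-order terms one cannot do better. Koch and Tataru \cite{KT2} constructed compactly supported solutions of $\Delta u=W\cdot\nabla u$ with $W\in L^p$, and of $\Delta u=Vu$ with $V\in L^{p/2}$, for each $p<n$. To our knowledge, no earlier result covers all real magnetic potentials in $L^p$, or all uniformly elliptic scalar conductivities in $W^{1,p}$, for any $p<n$ when $n\ge3$.

The exponent $n-1$ has a heuristic explanation. At frequency $\tau$, a potential of size $\tau$ on a ball of radius $\tau^{-1}$ contributes $\tau^{p-n}$ to $\int|A|^p$. In the presence of a maximum principle, it should take about $\tau$ such balls to produce decay of order $e^{-\tau}$. The total cost $\tau^{p-n+1}$ is unbounded exactly when $p>n-1$. We do not treat the endpoint $p=n-1$, and we construct no counterexample below it. Strong unique continuation is false under our hypotheses, as the potential $|x|^{-2-\e}$ shows.

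If unique continuation fails, then after an inversion $|u|e^{\zeta\cdot x}$ has a sharp peak for some large $\zeta$. We call this a \emph{well} of $-\log|u|$. A Carleman estimate shows that each well contains a definite amount of $\int|A|^p$, but one well gives far too little. We therefore vary $\zeta$ and select, by averaging, a smaller well that contains no more than its share of the potential. Iteration gives a contradiction.

The use of many linear weights with disjoint regions of concentration is Wolff's idea \cite{Wo}, and the covering argument in Section \ref{s:avg} is a variant of his lemma. Averaging over the direction of the weight is also standard in the Calder\'on problem \cite{HT,Ha}. Wolff's count of the regions amounts to using the Monge--Amp\`ere measure of a convex envelope. We use instead the $(n-1)$-Hessian measure of an $(n-1)$-convex envelope, in the sense of Trudinger and Wang \cite{TW}. Its scaling matches $L^{n-1}$. The danger is that this measure may sit at very high frequencies, where a singular potential is cheap. An integral identity and the maximum principle rule this out.

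In Section \ref{s:ah} we reduce both theorems to a statement about almost harmonic functions. Section \ref{s:wells} defines wells and states two propositions. The first is proved in Section \ref{s:cost} and the second in Sections \ref{s:mob}--\ref{s:avg}. Section \ref{s:proof} completes the proof.

\section{Almost harmonic functions}\label{s:ah}

We may assume that $p=n-1+\delta$ with $0<\delta\le1$. Let $u$ be a measurable function on an open set, let $U\ge0$ be bounded and upper semicontinuous, and let $\nu$ be a finite measure. We call $(u,U,\nu)$ \emph{almost harmonic} if there is a constant $C_0\ge2$ with the following properties. Here $B$ is any ball, of radius $r$, such that $C_0B$ lies in the domain.
\begin{enumerate}
\item[(A1)] $|u|\le C_0U$ almost everywhere, and $\sup_BU\le C_0\fint_{C_0B}|u|$.
\item[(A2)] There is a harmonic function $h$ on $B$ such that
\[\fint_B|u-h|\le C_0\big(r^{p-n}\nu(C_0B)\big)^{1/p}\sup_{C_0B}U .\]
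\item[(A3)] $\max_{\overline D}U=\max_{\partial D}U$ for every relatively compact open set $D$.
\end{enumerate}

\begin{theorem}\label{general}
If $(u,U,\nu)$ is almost harmonic on a connected open set and $u$ vanishes on a nonempty open subset, then $U=0$.
\end{theorem}

\begin{lemma}\label{red}
The solutions in Theorems \ref{main} and \ref{cond} belong to almost harmonic triples on a ball around each point of $\Omega$.
\end{lemma}

\begin{proof}
If $\Delta u=\dv F+G$ on $2B$, then subtracting a Newtonian potential gives a harmonic $h$ with
\begin{equation}\label{newt}
\fint_B|u-h|\le Cr\fint_{2B}|F|+Cr^2\fint_{2B}|G| .
\end{equation}

Let $u$ solve \eqref{mag}. Then $|u|\in H^1_\loc$, and Kato's inequality \cite{Ka} gives $\Delta|u|\ge-V_-|u|$. On a small ball there is a solution of $\Delta h_0+V_-h_0=0$ with $1\le h_0\le2$. The function $|u|/h_0$ is a subsolution for the uniformly elliptic operator $\dv(h_0^2\nabla)$. Let $U(x)$ be the limit of its essential suprema on balls shrinking to $x$. After the ball is shrunk, (A1) and (A3) follow from local boundedness and the weak maximum principle \cite[Chapter 8]{GT}.

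Testing \eqref{mag} against a cutoff times $\bar u$ gives $\fint_{2B}|\nabla_Au|^2\le Cr^{-2}\sup_{4B}U^2$. Now
\[\Delta u=-i\dv(Au)-iA\cdot\nabla_Au+Vu .\]
So \eqref{newt} is at most $C(\omega+\omega^2)\sup_{4B}U$, where $\omega^2=r^2\fint_{2B}(|A|^2+|V|)$. If $\omega\ge1$, we take $h=0$ instead. Since $p\ge2$, this proves (A2) with $d\nu=(|A|^2+|V|)^{p/2}dx$.

For the conductivity equation, take $U=|u|$, which is continuous. If $\gamma_B$ is the mean of $\gamma$ on $2B$, then $\Delta u=\dv((1-\gamma/\gamma_B)\nabla u)$. The inequalities of Poincar\'e and Caccioppoli and \eqref{newt} give (A2) with $d\nu=|\nabla\gamma|^pdx$.
\end{proof}

Let $M$ be a M\"obius transformation with conformal factor $|M'|$, and write $M^*\nu(Y)=\nu(M(Y))$. If $|M'|$ is bounded above and below on a convex open set that $M$ maps into the domain, then
\begin{equation}\label{kelvin}
\big(|M'|^{(n-2)/2}u\circ M,\ U\circ M,\ M^*\nu\big)
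\end{equation}
is almost harmonic there. The new constant depends only on $C_0$, $n$ and these bounds. This holds because $M$ maps balls to balls and the Kelvin transform preserves harmonic functions.

\section{Wells}\label{s:wells}

Let $f$ be lower semicontinuous, with values in $(-\infty,\infty]$. A \emph{well} $W$ of $f$ consists of a center $y_0$ with $f(y_0)<\infty$, a slope $\zeta\in\R^n$, a depth $t>0$, and a positive definite quadratic form $q$. We require that the ellipsoid $E=y_0+\{q\le1\}$ lie in the domain of $f$ and have semiaxes $\ell=\ell_1=\ell_2\ge\dots\ge\ell_n$, and that
\begin{equation}\label{well}
f(y)\ge f(y_0)+\zeta\cdot(y-y_0)+t\,q(y-y_0)\ \text{ on }E,\qquad t/\ell_n\le g:=|\zeta| .
\end{equation}
The \emph{floor} and the \emph{mass} of $W$ are
\[S=\{y\in E: f(y)\le f(y_0)+\zeta\cdot(y-y_0)+t\},\qquad m=t\prod_{i=3}^n\frac t{\ell_i}.\]
Given a finite measure $\pi$, we set
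\[\mathcal R(W,\pi)=\frac{\pi(S)}{m}\,g^{n-1-\delta}(g\ell)^{\kappa},\qquad\kappa=\frac{3\delta}4 .\]

Throughout, $\alpha>0$ is small depending on $n$ and $\delta$, and $T$ is large depending on $\alpha$ and $C_0$. Let $\nu_r$ be the measure $r^{-n}\nu(B(y,r))\,dy$.

\begin{proposition}\label{cost}
Let $(u,U,\nu)$ be almost harmonic, and let $W$ be a well of $-\log U$ with $t\ge T^\alpha$ and $g\ell\le T$. If $r=g^{-1}\log^2T$, then
\[g^{n-p}\,\nu_r(S)\ge(\log T)^{-C}(g\ell_n)^{2-n}.\]
\end{proposition}

\begin{proposition}\label{descent}
Suppose that $e^{-f}$ satisfies (A3). Let $W$ be a well of $f$ with $g\ell/t\le T$, and let $\pi$ be a finite measure. Then there are a M\"obius transformation $M$ and a well $W'$ of $f\circ M$, centered at $0$, such that
\[\mathcal R(W',M^*\pi)\le\mathcal R(W,\pi),\quad t'\ge T^{-2\alpha}t,\quad g'\le Tg,\quad g'\ell'\le T^{-\alpha^3/4}g\ell .\]
Moreover, $M(E')\subset E$, $M(B(0,2\ell'))\subset B(y_0,2\ell)$, and $\frac12\le|M'|\le2$ on $B(0,2\ell')$.
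\end{proposition}

\section{The cost of a well}\label{s:cost}

Let $|\zeta|=1$. The operator $\Delta_\zeta=e^{\zeta\cdot y}\Delta e^{-\zeta\cdot y}$ has symbol $P(\xi)=1-|\xi|^2-2i\zeta\cdot\xi$, which vanishes simply on a sphere of codimension two. If $\hat w$ is supported where $|P|\le\mu\le c$, then
\begin{equation}\label{band}
\|w\|_{2n/(n-2)}\le C\mu^{(n+2)/2n}\|w\|_2 .
\end{equation}
This follows from the Stein--Tomas theorem in $\zeta^\perp$ and Bernstein's inequality in the direction $\zeta$. See \cite[Section 3]{Ha}, which follows \cite{KRS}.

\begin{lemma}\label{carl}
Let $k=2p/(p-1)$. If $w\in C_0^\infty$ is supported in a slab of width $d\ge2$, in any direction, then
\[\|w\|_k\le Cd^{(n-2)/p}(\log d)^2\|\Delta_\zeta w\|_{k'} .\]
\end{lemma}

\begin{proof}
Let $\mu_0=cd^{-2}$ and $\|w\|_X^2=\int(|P|+\mu_0)|\hat w|^2$. Interpolating \eqref{band} with $L^2$ gives the constant $C\mu^{(n+2)/4p}$ in $L^k$. Since $p\le n$, we have
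\[\mu^{(n+2)/4p-1/2}\le\mu_0^{-(n-2)/4p}\qquad(\mu_0\le\mu\le1).\]
Sum over dyadic $\mu\ge\mu_0$, and use Sobolev embedding where $|P|\ge c$. This gives $\|w\|_k\le Cd^{(n-2)/2p}(\log d)\|w\|_X$, and the dual bound follows.

On each line normal to the slab, $\sup|\hat w|^2\le Cd\int|\hat w|^2$. The set $\{|P|\le\mu_0\}$ meets such a line in length at most $C\mu_0^{1/2}$. For small $c$, this set therefore carries at most half of $\|\hat w\|_2^2$. Hence
\[\|w\|_X^2\le C\int|P||\hat w|^2\le C\|\Delta_\zeta w\|_{X^*}\|w\|_X,\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cost}]
Rescale so that $y_0=0$, $g=1$ and $U(0)=1$. This replaces $\nu$ by $g^{n-p}$ times its dilate, and now $t\le\ell_i\le T$. The function $a=Ue^{\zeta\cdot y}$ satisfies $a(0)=1$ and $a\le e^{-tq}$ on $E$. The floor is $S=E\cap\{a\ge e^{-t}\}$.

Let $\varrho$ be a radial mollifier supported in the unit ball, and let $v=e^{\zeta\cdot y}(\varrho*u)$. For a large constant $L$, put
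\[a^*(y)=\sup_{B(y,L)}a,\qquad\omega(y)=\min\{1,\nu(B(y,L))^{1/p}\}.\]
Convolution with $\varrho$ fixes harmonic functions. So (A1) and (A2) give, on $\frac34E$,
\begin{equation}\label{loc}
|v|+|\nabla v|\le Ca^*,\qquad|\Delta_\zeta v|\le C\omega a^*,\qquad a(y)\le C\|v\|_{L^1(B(y,L))}+C\omega(y)a^*(y).
\end{equation}
Fix a large $N=N(n)$. Let $\mathcal A=\frac34E\cap\{a^*\ge T^{-N}\}$ and $\mathcal A'=\mathcal A+B(0,2L)$. Since $t\ge T^\alpha$, both sets lie in $\frac14E$. We claim that
\begin{equation}\label{Ap}
\nu(\mathcal A')\ge c\,\ell_n^{2-n}(\log T)^{-2p}.
\end{equation}
We may assume that $\nu(\mathcal A')$ is smaller than any given constant.

Let $w=\chi v$, where $\chi$ is a cutoff equal to $1$ on $\frac12E$ and supported in $\frac23E$. Let $Y=\|a^*\|_{L^k(\frac34E)}$, so that $Y\ge c$. Take the supremum of the last inequality in \eqref{loc} over $B(y,L)$, and then the $L^k$ norm over $y\in\mathcal A$. This gives
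\[Y\le C\|w\|_k+C\nu(\mathcal A')^{1/p}Y+CT^{n-N},\]
so $Y\le C\|w\|_k$. Since $1/k'=1/p+1/k$, the first two inequalities in \eqref{loc} give
\[\|\Delta_\zeta w\|_{k'}\le C\nu(\mathcal A')^{1/p}Y+CT^{n-N}.\]
Lemma \ref{carl} with $d=2\ell_n$ now proves \eqref{Ap}.

Each point of $\mathcal A'$ is within $3L$ of a point $z$ with $a(z)\ge\frac12T^{-N}$. By (A1), $a(z)\le C\fint_{B(z,C_0)}a$. Thus either $a\ge ca(z)$ on a subset of this ball of measure $c$, or we can move to a point of the ball where $a>2a(z)$. Since $a\le1$, we can move at most $C\log T$ times, and we stay in $\frac14E$. It follows that $|S\cap B(y,\log^2T)|\ge c$ for all $y\in\mathcal A'$. The proposition follows from \eqref{Ap} and Fubini's theorem.
\end{proof}

\section{A change of variables}\label{s:mob}

Call a $C^2$ function \emph{pseudoconvex} if the sum of the two smallest eigenvalues of its Hessian is nonnegative. A M\"obius transformation turns a pseudoconvex lower bound into a linear one. In Sections \ref{s:mob}--\ref{s:avg}, the constants $c$ and $C$ depend only on $n$ and $\delta$.

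\begin{lemma}\label{straight}
Let $D=y+\{Q\le1\}$ be an ellipsoid with semiaxes $\rho=\rho_1=\rho_2\ge\dots\ge\rho_n$, and let $X\ge2$. Let $\psi$ be pseudoconvex on $B(y,\rho)$, with $|D^j\psi|\le X\tau\rho^{-j}$ for $j=2,3$. Suppose that $f-\psi\ge\tau Q(\cdot-y)$ on $D$, with equality at $y$. Then there are a M\"obius transformation $M$ and a well $W'$ of $f\circ M$, centered at $0$, with
\[X^{-C}\tau\le t'\le\tau,\qquad X^{-C}\rho_i\le\ell_i'\le\rho_i,\qquad g'\le|\nabla\psi(y)|+X^C\tau/\rho_n .\]
We have $M(E')\subset D$, and $f-\psi\le\tau$ on $M(S')$. The ball $B(0,2\ell')$ is mapped into $B(y,\rho)$, and $\frac12\le|M'|\le2$ on it.
\end{lemma}

\begin{proof}
Normalize so that $y=0$ and $\rho=\tau=1$, and let $\lambda=1/(8X)$. If $\rho_n>\lambda$, replace $D$ by the ball of radius $\rho_n$ and rescale. So we may assume that either $\rho_n\le\lambda$ or $Q=|v|^2$. In the first case, let $\omega$ be a unit vector along the shortest axis. In the second, let $\omega$ be a unit eigenvector of $D^2\psi(0)$ with nonnegative eigenvalue. Choose its sign so that $\omega\cdot\nabla\psi(0)\ge0$.

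We first make the slope large. Let $v^1$ minimize $f-\psi-\frac12Q-\lambda\,\omega\cdot v/\rho_n$ on $D$. Then $\frac12Q(v^1)\le\lambda\,\omega\cdot v^1/\rho_n$, so $\omega\cdot v^1\ge0$ and $Q(v^1)\le4\lambda^2$. Hence
\[f-\psi_1\ge\tfrac12Q(\cdot-v^1)\quad\text{on }D,\]
with equality at $v^1$, where $\psi_1-\psi$ is affine and at most $\frac12$ in size on $D$. The gradient of $\psi_1$ at $v^1$ is
\[\xi=\nabla\psi(v^1)+\tfrac12\nabla Q(v^1)+\lambda\omega/\rho_n .\]
We have $\omega\cdot\nabla\psi(v^1)\ge-2X\lambda$ in the first case, and $\omega\cdot\nabla\psi(v^1)\ge-2X\lambda^2$ in the second. In both cases $|\xi|\ge\lambda/(2\rho_n)$.

Let $H=D^2\psi(v^1)$ and $a=-H\xi/(2|\xi|^2)$, so that $|a|\le8X^2\rho_n$. Define
\[M(v)=v^1+\frac{v-|v|^2a}{1-2a\cdot v+|a|^2|v|^2}=v^1+v+2(a\cdot v)v-|v|^2a+O(|a|^2|v|^3).\]
The Hessian of $\psi_1\circ M$ at $0$ is $H+2(a\otimes\xi+\xi\otimes a)-2(a\cdot\xi)I$. It annihilates $e=\xi/|\xi|$. As a form on $e^\perp$ it equals $H+H(e,e)I$, which is nonnegative by pseudoconvexity. For $|v|\le X^{-C}$ we therefore have
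\[\psi_1(Mv)\ge f(v^1)+\xi\cdot v-X^C|v|^3,\qquad Q(Mv-v^1-v)^{1/2}\le X^CQ(v).\]
If $\lambda_1$ is a sufficiently negative power of $X$, it follows that
\[f(Mv)\ge f(v^1)+\xi\cdot v+\tfrac14Q(v)\quad\text{when }Q(v)\le\lambda_1^2 .\]
This is a well of depth $\lambda_1^2/4$. On the image of its floor, $f-\psi_1\le\frac12$. The other assertions are immediate.
\end{proof}

\section{An envelope and an integral identity}\label{s:env}

Let $\sigma(H)$ be the trace of the cofactor matrix of $H$, that is, the $(n-1)$st elementary symmetric function of its eigenvalues. Let $\mathcal C$ be the closure of the component of $\{\sigma>0\}$ that contains the identity. It is a convex cone. Each matrix in $\mathcal C$ is either positive semidefinite or satisfies
\begin{equation}\label{cone}
\lambda_1<0<\lambda_2\le\dots\le\lambda_n,\qquad\textstyle\sum_i\lambda_i^{-1}\le0 .
\end{equation}
In particular $\lambda_1+\lambda_2\ge0$. A continuous function is \emph{$(n-1)$-convex} if the Hessians of its mollifications lie in $\mathcal C$. This is a local property. It is preserved by convex combinations and by locally bounded suprema. See \cite{CNS,TW} for these facts.

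We now begin the proof of Proposition \ref{descent}. Translate and rescale $y$ and $f$ so that $y_0=0$, $f(0)=0$ and $\ell=t=1$, and use the axes of $E$ as coordinates. Then $1\le1/\ell_n\le g\le T$. Set $f=\infty$ outside $E$, and let
\[\e=T^{-\alpha^3},\qquad\beta=\delta/2,\qquad\eta=\e^{1/\beta},\qquad F=f-\eta|y|^2 .\]
For any function $F$, write $F_\e(x)=\min_y\big(F(y)+|x-y|^2/2\e\big)$. Put
\[\Phi(y)=\zeta\cdot y+\tfrac1{100}(1+q(y)),\qquad\phi_0=\Phi_\e .\]
Thus $\phi_0$ is a strictly convex quadratic polynomial. Let $\phi$ be the largest $(n-1)$-convex function below $\min(F_\e,\phi_0)$.

\begin{lemma}\label{flux}
The function $\phi$ is $C^{1,1}$, and $-I/2\e\le D^2\phi\le I/\e$. There are a number $s$ with $\eta g\le s\le Cg$ and a measurable set $\Gamma$ with
\begin{equation}\label{Gamma}
\e^{1-n}|\Gamma|\ge\frac{c\,m}{\log T}\Big(\frac sg\Big)^{n-1+\beta},
\end{equation}
on which
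\[\phi=F_\e<\phi_0,\qquad|\nabla\phi|\le s,\qquad|\partial_i\phi-\zeta_i|\le C(\e^{-1/2}+\ell_i^{-1}).\]
Either $s\ge g/2$ or $g\le C\e^{-1/2}$.
\end{lemma}

\begin{proof}
\emph{Step 1: regularity.} The obstacle is semiconcave with constant $1/\e$. So $\frac12(\phi(x+z)+\phi(x-z))-|z|^2/2\e$ is a competitor, and $D^2\phi\le I/\e$. The lower bound follows from \eqref{cone}.

Let $G=\{\phi<\phi_0\}$, $d\mu=\sigma(D^2\phi)dx$ and $d\mu_0=\sigma(D^2\phi_0)dx$. Suppose that $\phi$ is twice differentiable with $\sigma(D^2\phi)>0$ at a point where it is below the obstacle. Then its maximum with a suitable quadratic near that point is a larger competitor. Hence $\mu|_G$ is carried by $\{\phi=F_\e\}$.

The tangent plane of $\Phi$ at any point with $q\ge4$ lies below $F$. Therefore $\phi=\phi_0$ outside the ellipsoid
\[K=\{y+\e\nabla\Phi(y):q(y)\le4\},\]
whose diameter is at most $Cg$. On $K$ we have $|\nabla\phi_0-\zeta|\le g/25$ and $|\partial_i\phi_0-\zeta_i|\le1/\ell_i$. Since $F\ge\Phi-1$, we also have $\phi_0-1\le\phi\le\phi_0$. Interpolation with the Hessian bound gives $|\nabla(\phi-\phi_0)|\le C\e^{-1/2}$. This proves the bound on $\partial_i\phi-\zeta_i$ on $G$. It also shows that $|\nabla\phi|\ge g/2$ on $G$ unless $g\le C\e^{-1/2}$.

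\emph{Step 2: the maximum principle.} Let $y_*\notin K$ be the minimum point of $\Phi$ and of $\phi_0$. We claim that
\begin{equation}\label{drain}
\text{each $x$ can be joined to $y_*$ by a path in }\{\phi<\phi(x)+2\eta\}.
\end{equation}
By (A3), every component of a compact set $\{f\le a\}$ meets $\partial E$, where $\Phi<f$. Hence every nonempty sublevel set of $\Psi=\min(f,\Phi)$ is connected and contains $y_*$. The same holds for $\{\Psi_\e<a\}$, which is a union of balls centered at all the points of $\{\Psi<a\}$.

Our obstacle lies between $\Psi_\e-\eta$ and $\Psi_\e$. So a component $D$ of $\{\phi<a\}$ that does not contain $y_*$ misses $\{\Psi_\e<a\}$. Replacing $\phi$ by $\max(\phi,a-\eta)$ on $D$ then gives a competitor. Thus $\phi\ge a-\eta$ on $D$, which proves \eqref{drain}.

\emph{Step 3: the identity.} Let $\tilde\phi$ and $\tilde\phi_0$ be mollifications at a scale that will tend to zero. They agree outside a small neighborhood $\tilde K$ of $K$, and $\tilde\phi$ satisfies \eqref{drain} with $3\eta$ in place of $2\eta$. Put $h=\tilde\phi-\xi\cdot x$ and $h_0=\tilde\phi_0-\xi\cdot x$, and let $n(\xi,a)$ be the number of components of $\{h<a\}$.

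For almost every $\xi$, the function $h$ is a proper Morse function. By \eqref{cone}, its critical points have index $0$ or $1$. Since $\R^n$ is contractible and there is no point of index $2$, each point of index $1$ merges two components. Hence
\[\mathcal P(\xi):=\int_{\R}\big(n(\xi,a)-1_{a>\min h_0}\big)\,da=\sum_{\text{index }1}h-\sum_{\text{index }0}h+\min h_0 .\]

Let $\chi$ be smooth, and write $H=D^2\tilde\phi$ and $\mathcal L=x\cdot\nabla\tilde\phi-\tilde\phi$. The rows of $\cof H$ are divergence free, and $\nabla\mathcal L=Hx$. So
\[\dv\Big(\cof H\,\big[\chi(\nabla\tilde\phi)\,x-\mathcal L\,(\nabla\chi)(\nabla\tilde\phi)\big]\Big)=\chi(\nabla\tilde\phi)\,\sigma(H)-\mathcal L\,(\Delta\chi)(\nabla\tilde\phi)\det H .\]
Subtract the same formula for $\tilde\phi_0$, integrate, and apply the area formula to the last terms. The Hessians converge boundedly almost everywhere as the mollification is removed. Therefore
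\begin{equation}\label{identity}
\int_G\chi(\nabla\phi)\,d\mu-\int_G\chi(\nabla\phi_0)\,d\mu_0=\lim\int\Delta\chi(\xi)\,\mathcal P(\xi)\,d\xi .
\end{equation}
Taking $\chi=1$ gives $\mu(G)=\mu_0(G)$. Below we take $\chi=|\cdot|^{2-n}*\varrho$ for a smooth probability density $\varrho$, so that $\Delta\chi=-c_n\varrho$.

\emph{Step 4: the total mass.} Let $\varrho$ be a bump adapted to the ellipsoid $\sum\ell_i^2(\xi_i-\zeta_i)^2\le c$. There
\[\min(\Phi-\xi\cdot y)\ge\tfrac1{200},\qquad\min(F-\xi\cdot y)\le0 .\]
Passing to $\Phi_\e$ and $F_\e$ lowers both minima by $\e|\xi|^2/2$. So $\mathcal P\ge\min h_0-\min h\ge c$. The $\varrho$-measure of any ball of radius $R$ is at most $C\min(R^n,R^{n-2})/m$, and $m\le T^{n-2}$. Hence $\chi\le Cm^{-1}\log T$, and \eqref{identity} gives
\begin{equation}\label{total}
\mu(G)=\mu_0(G)\ge cm/\log T .
\end{equation}

\emph{Step 5: the mass at bounded slopes.} Let $r=\eta g$, and let $\varrho$ be a bump adapted to $B(0,r/2)$. Then $\chi(\xi)$ is comparable to $(r+|\xi|)^{2-n}$.

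For $|\xi|\le r$, the minimum point $x_\xi$ of $h_0$ lies outside $\tilde K$. All other local minima of $h$ lie in $\tilde K$. Let $N(\xi)$ be their number. Starting from one of them, $x$, follow the path in \eqref{drain} until it leaves $\tilde K$, and then take the segment to $x_\xi$. On the segment $h\le h_0$, and the convex function $h_0$ decreases. So $h\le h(x)+Crg$ along the whole route. It follows that
\[\mathcal P(\xi)\le Crg\,N(\xi).\]

Define $J(s)=s^{2-n}\mu(G\cap\{|\nabla\phi|\le s\})$. At a local minimum, $\det H\le\e^{-1}\sigma(H)$. The area formula therefore gives
\[\limsup\int\varrho N\,d\xi\le C\e^{-1}r^{-2}J(r).\]
Inserting these bounds into \eqref{identity}, we obtain
\[g^{2-n}\mu(G)\le C\sum_{j\ge0}J(2^jr)+\frac{Cg}{\e r}J(r).\]
The terms with $2^jr$ larger than a big multiple of $g$ can be absorbed, because $n\ge3$. Since $(r/g)^\beta=\e$, some $s=2^jr\le Cg$ must satisfy
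\[J(s)\ge c\,g^{2-n}\mu(G)\,(s/g)^{1+\beta}.\]
Let $\Gamma=G\cap\{\phi=F_\e,\ |\nabla\phi|\le s\}$. Then $\mu(\Gamma)=s^{n-2}J(s)$ and $\mu(\Gamma)\le C\e^{1-n}|\Gamma|$. Together with \eqref{total}, this proves \eqref{Gamma}.
\end{proof}

\section{Averaging over slopes}\label{s:avg}

We now finish the proof of Proposition \ref{descent}, keeping the notation of Section \ref{s:env}. For $z\in\R^n$ and $y\in E$, put
\[d(z,y)=F(y)+|z-y|^2/2\e-F_\e(z)\ge0 .\]
One may think of $(z-y)/\e$ as a slope at $y$. We only use points where $F$ is finite. The function $d(\cdot,y)$ is convex, and $d(\cdot,y')-d(\cdot,y)$ is affine with gradient $(y-y')/\e$. In particular,
\begin{equation}\label{d1}
d(z+v,y)\le d(z,y)+2\e^{-1}q^*(v)^{1/2},\qquad q^*(v)=\textstyle\sum\ell_i^2v_i^2 .
\end{equation}

For $x\in\Gamma$, let $\xi_x=\nabla\phi(x)$ and $y_x=x-\e\xi_x$. Then $d(x,y_x)=0$. From $\phi\le F_\e$ we get $F(y)\ge\phi(y+\e\xi_x)-\e|\xi_x|^2/2$. The bounds $D^2\phi\ge-I/2\e$ and $F_\e(x)\le\phi_0(x)$ now give
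\begin{equation}\label{d2}
d(x,y)\ge|y-y_x|^2/4\e,\qquad d(x,y)\le\tfrac1{10}\ \Longrightarrow\ y\in S\cap\tfrac12E .
\end{equation}
For the implication, note that $F(y)\le\Phi(y)+d(x,y)$.

\subsection*{Cells}
Tile $\R^n$ by boxes with sides $b_i=\min(\e s,\sqrt\e+\e/\ell_i)$, and let $\bar\tau=\min(1,\e s^2)$. By the last assertion of Lemma \ref{flux}, $\bar\tau g\le Cs$. Hence
\begin{equation}\label{box}
b_1=b_2\le2\sqrt{\e\bar\tau},\qquad b_i\ge\sqrt{\e\bar\tau},\qquad b_i\ge c\,\e\bar\tau/\ell_i .
\end{equation}
For $x\in\Gamma$, let $\mathcal B$ be the box containing $x$, and define the convex \emph{cells}
\[Z_\tau(y)=\{z\in3\mathcal B:d(z,y)\le\tau\}.\]

Let $\tau_*$ be a dyadic number comparable to $T^{-\alpha}$, and let $C_1=C_1(\alpha)$ be large. Call $x$ \emph{sharp} if, for some dyadic $\tau\ge\tau_*$, it lies in a cell $Z_\tau(y)$ that contains an $(n-1)$-dimensional disc of radius $C_1\sqrt{\e\tau}$. By \eqref{box}, this forces $\tau\le CC_1^{-2}\bar\tau$. In this case let $\tau_0$ be the largest such $\tau$, and let $y^0$ be a corresponding $y$. Otherwise call $x$ \emph{flat}, and put $\tau_0=\tau_*$ and $y^0=y_x$. Set
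\[(\theta,\Lambda)=\big(\tfrac12,\ \e^{-\kappa/4n}\big)\ \text{ if $x$ is sharp},\qquad(\theta,\Lambda)=\big(\tfrac12\e\eta,\ \tau_*^{-\kappa/4n}\big)\ \text{ if $x$ is flat}.\]
Let $\Theta=C_2/\theta$, where $C_2=C_2(n)$ is large. By \eqref{d1} and \eqref{box},
\begin{equation}\label{fat}
Z_{2\tau_0}(y^0)\supset x+c\,\e\tau_0\{q^*\le1\}.
\end{equation}

Given a cell $Z=Z_\tau(y)$, let $z$ be the center of its John ellipsoid, and put
\[\Sigma=\{y'\in E:d(z,y')\le\Theta\tau\},\qquad\tau^+=4n\Theta\tau .\]
If $y'\in\Sigma$, the affine function $d(\cdot,y')-d(\cdot,y)$ is at least $-\tau$ on $Z$ and at most $\Theta\tau$ at $z$. Since $Z-z\subset-n(Z-z)$, it follows that
\begin{equation}\label{engulf}
Z\subset Z_{\tau^+}(y')\quad\text{for all }y'\in\Sigma .
\end{equation}

Start with $Z=Z_{2\tau_0}(y^0)$. Whenever some $y'\in\Sigma$ has $|Z_{\tau^+}(y')|>\Lambda|Z|$, replace $Z$ by $Z_{\tau^+}(y')$. All these cells have volume between $T^{-2n}$ and $CT^n$. So the process stops after at most $C\alpha^{-3}$ steps if $x$ is sharp, and at most $C\alpha^{-1}$ steps if $x$ is flat. From now on $Z=Z_\tau(y)$ is the last cell. It contains $x$.

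We write $a\lessapprox b$ for $a\le C(\alpha)b$ in the sharp case, and for $a\le T^{C\alpha^2}b$ in the flat case. Then $\tau^+\lessapprox\tau_0$, with a constant independent of $C_1$. So $\tau^+\le\bar\tau/10$ if $C_1$ is large and $\alpha$ is small. By \eqref{engulf} and \eqref{d2}, we have $\Sigma\subset S\cap\frac12E$.

Let $a_1\le\dots\le a_n$ be the semiaxes of the John ellipsoid of $Z$. Since $\tau\ge2\tau_0$, the definition of $\tau_0$ gives
\begin{equation}\label{a2}
a_2\le C_1\sqrt{2\e\tau},\qquad\text{and }\ a_2\ge cC_1\sqrt{\e\tau_0}\ \text{ if $x$ is sharp}.
\end{equation}

\subsection*{Choice of a cell}
Divide $\Gamma$ into $O(\log T)$ classes according to the type of $x$ and the final value of $\tau$. For each class and each box, choose a maximal family of final cells whose sets $\Sigma$ are disjoint. This family is finite, since cells with nearby centers have intersecting sets $\Sigma$.

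For any other point $x'$ of the same class and box, the corresponding set $\Sigma'$ meets a chosen $\Sigma$ at some $y'$. By \eqref{engulf}, $x'\in Z_{\tau^+}(y')$. This convex set contains $Z$ and has volume at most $\Lambda|Z|$, so it lies in the $C\Lambda$-fold dilate of $Z$ about $z$. Summing over all chosen cells, we find $|\Gamma|\le C\sum\Lambda^n|Z|$.

If $y'\in\Sigma$, then $|y'-y_x|\le2\sqrt{\e\bar\tau}$ by \eqref{d2}. By Lemma \ref{flux}, the $i$th component of $x-y_x$ lies in a fixed interval of length $Cb_i$. Thus a given $y'$ arises from a bounded number of boxes, and $\sum\pi(\Sigma)\le C\pi(S)\log T$. We fix a cell with
\begin{equation}\label{share}
\pi(\Sigma)\le C\Lambda^n\,\frac{|Z|}{|\Gamma|}\,\pi(S)\log T .
\end{equation}

\subsection*{A pseudoconvex lower bound}
Write $v=y'-y=(v_1,v')$ in coordinates along the John axes, and let $\|v\|=\e^{-1}(\sum a_i^2v_i^2)^{1/2}$. The function $d(\cdot,y')-d(\cdot,y)$ is at least $-\tau$ on the John ellipsoid, so
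\begin{equation}\label{dlow}
d(z,y')\ge\|v\|-\tau .
\end{equation}
Let $\rho=R\sqrt{\e\tau/\theta}$, where $R=R(n)$ is large. We claim that there is a smooth pseudoconvex $\psi$ with
\[|\nabla\psi(y)|\le Cs,\qquad|D^2\psi|\le C\e^{-1},\qquad|D^3\psi|\le C\e^{-3/2}\tau^{-1/2},\]
such that $w=f-\psi$ satisfies
\begin{equation}\label{w}
w(y)\le C\tau,\qquad w(y')\ge\theta\big(d(z,y')+|v|^2/\e\big)-C\tau\quad(y'\in E,\ |v|\le\rho).
\end{equation}

In the sharp case, take
\[w=d(z,y')+(v_1^2-2|v'|^2)/\e .\]
Then $\psi=f-w$ is quadratic, with Hessian $\e^{-1}\operatorname{diag}(-3,3,\dots,3)+2\eta I$. For large $C_1$, \eqref{a2} gives $\rho\le a_2/6$. Hence $\|v\|\ge6|v'|^2/\e$ when $|v|\le\rho$, and \eqref{w} follows from \eqref{dlow}.

In the flat case, let $\bar\phi$ be the mollification of $\phi(\cdot+\e\xi_x)-\e|\xi_x|^2/2$ at scale $\sqrt{\e\tau}$. Then $F-\bar\phi\ge-C\tau$. Since $d(x,y)\le\tau$, we also have $F(y)-\bar\phi(y)\le C\tau$. Take
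\[w=(1-\theta)(F-\bar\phi)+\theta\,d(z,y')+(\eta-\theta/2\e)|v|^2 .\]
Then \eqref{w} holds because $\eta=2\theta/\e$, and $\psi=f-w$ differs from $(1-\theta)\bar\phi$ by an affine function. In both cases the bound on $\nabla\psi(y)$ follows from $|z-y|\le C\e s$ and $\tau\le\e s^2$.

\subsection*{The new well}
Define
\[Q(v)=\sum v_i^2/\rho_i^2,\qquad\rho_1=\rho_2=\rho,\qquad\rho_i=\min\Big(\rho,\frac{R^2\e\tau}{\theta a_i}\Big)\quad(i\ge3).\]
On $D=E\cap(y+\{Q\le1\})$, the bounds \eqref{dlow} and \eqref{w} give
\[w\ge\tfrac12\theta\,d(z,\cdot)+\tfrac12R^2\tau Q-C\tau .\]
Let $y^1$ minimize $w-\frac14R^2\tau Q$ on $D$. The minimum is at most $C\tau$, so $Q(y^1-y)\le\frac14$ for large $R$. Adding an affine function to $\psi$, we obtain $\psi_1$ such that
\[f-\psi_1\ge\tfrac14R^2\tau\,Q(\cdot-y^1)\ \text{ on }D,\quad\text{with equality at }y^1 .\]
At any point of $D$ where $f-\psi_1\le\frac14R^2\tau$, we have $d(z,\cdot)\le CR^2\tau/\theta$. If $C_2$ is large, such a point lies in $\Sigma$. In particular $y^1\in\frac12E$.

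By \eqref{a2}, $\|v\|\lessapprox\tau Q(v)^{1/2}$. By \eqref{fat}, $\|v\|\ge c\tau_0q(v)^{1/2}$. Hence $q\lessapprox Q$, and $D$ contains $y^1+\{Q\le\lambda^2\}$ for some $\lambda\gtrapprox1$. Apply Lemma \ref{straight} to $\psi_1$ on this ellipsoid, with $X\lessapprox1$. Since $\tau/\rho_n\le Cs$ and $\rho/\e\lessapprox s$, we get a well $W'$ with $M(S')\subset\Sigma$ and
\[t'\gtrapprox\tau,\qquad\ell'\lessapprox\sqrt{\e\tau},\qquad g'\lessapprox s,\qquad m'\gtrapprox\tau\prod_{i\ge3}\frac{a_i}\e\gtrapprox\e^{1-n}|Z| .\]
The last inequality uses \eqref{a2}. Combining these bounds with \eqref{Gamma} and \eqref{share} gives
\begin{equation}\label{ratio}
\mathcal R(W',M^*\pi)\lessapprox\Lambda^n(\log T)^2\Big(\frac sg\Big)^{-\delta-\beta}\Big(\frac{s\sqrt{\e\tau}}g\Big)^{\kappa}\,\mathcal R(W,\pi).
\end{equation}

In the sharp case we use $\tau\le\bar\tau$. Either alternative at the end of Lemma \ref{flux} then gives $s\sqrt{\e\tau}/g\le C\sqrt\e\,(s/g)^2$. Since $2\kappa=\delta+\beta$, the factor in \eqref{ratio} is at most $C(\alpha)\e^{\kappa/4}(\log T)^2$. In the flat case $\tau\lessapprox T^{-\alpha}$ and $\eta\le s/g\le C$, so the factor is at most $T^{C\alpha^2-\alpha\kappa/4}$. Both are less than $1$ for small $\alpha$ and large $T$.

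The same estimates give $g'\ell'\le\e^{1/4}g$, $g'\le Tg$ and $t'\ge T^{-2\alpha}$. The properties of $M$ follow from Lemma \ref{straight}. Undoing the normalization proves Proposition \ref{descent}. \qed

\section{Proof of the main theorem}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{general}]
By (A1), $U$ vanishes on a nonempty open set. Suppose that $U\ne0$. By connectedness, there is an open ball, relatively compact in the domain, on which $U=0$ and whose boundary meets $\supp U$. Apply the inversion in this ball and a similarity. By \eqref{kelvin}, we may assume that the triple is defined on $B(0,2)$ and that
\[0\in\supp U\subset\{y_1\ge c_1|y|^2\},\qquad0<c_1\le1 .\]

Let $f=-\log U$, and let $y_T$ minimize $f+Ty_1-\frac12c_1T|y|^2$ on the closed unit ball. This function is at least $\frac12c_1T|y|^2-C$. Its minimum is at most $o(T)$, because $0\in\supp U$. So $y_T\to0$ as $T\to\infty$. Thus $f$ has a well $W_0$ on the ball of radius $\frac12$ about $y_T$, with depth $c_1T/8$ and slope $-Te_1+c_1Ty_T$.

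Let $\pi$ be the sum of the measures $\nu_{2^{-j}}$ for $0\le j\le\log^2T$. Its total mass is at most $C\log^2T$. Therefore
\begin{equation}\label{start}
\mathcal R(W_0,\pi)\le CT^{-\delta/4}\log^2T .
\end{equation}

Apply Proposition \ref{descent} repeatedly, as long as the depth exceeds $T^{3\alpha}$. Property (A3) is preserved at each step. We always have $t\le g\ell\le T$, and $g\ell$ decreases by a factor $T^{-\alpha^3/4}$ each time. So the process stops after at most $4\alpha^{-3}$ steps. It produces a M\"obius transformation $M$ and a well $W$ of $f\circ M$ with
\[T^\alpha\le t\le T^{3\alpha},\qquad g\ell\le T,\qquad g\le T^{C(\alpha)},\qquad\mathcal R(W,M^*\pi)\le\mathcal R(W_0,\pi).\]

On $B(0,2\ell)$, the factor $|M'|$ is bounded above and below by constants depending on $\alpha$. So the triple \eqref{kelvin} is almost harmonic, with a constant independent of $T$. For $r=g^{-1}\log^2T$, we have $(M^*\nu)_r(S)\le C(\alpha)M^*\pi(S)$. Now apply Proposition \ref{cost}. Since $m\le t^{n-1}\ell_n^{2-n}$, $g\ell\ge1$ and $n-1-\delta=(n-p)+(n-2)$, we obtain
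\[\mathcal R(W,M^*\pi)\ge(\log T)^{-C}\,t^{1-n}\ge T^{-3n\alpha}.\]
If $\alpha<\delta/(12n)$, this contradicts \eqref{start} for large $T$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{cond}]
Let $\Omega_0$ be the set of points near which $u$ vanishes. It is open and nonempty. By Lemma \ref{red} and Theorem \ref{general}, every point of $\Omega$ in the closure of $\Omega_0$ is the center of a ball on which $u=0$. Since $\Omega$ is connected, $\Omega_0=\Omega$.
\end{proof}

\end{document}
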